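\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathscr O}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\ee}{\mathbf e}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
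\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Unitary Shimura varieties of arbitrary signature]{On the Kodaira dimension of unitary Shimura varieties of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Shimura varieties attached to a Hermitian form of signature $(p,q)$, with $1\le p\le q$, over an imaginary quadratic field $E$.
We prove that they are of general type, for every $E$ and at every level, when $p+q\geq22$.
The bound drops to $17$ if $p\geq2$, and to $9$ if moreover $E\neq\Q(\sqrt{-1}),\Q(\sqrt{-3})$.
This removes the conditions $p+q\equiv1\pmod{w_E}$ and $p\geq w_E$, where $w_E=\#\OO_E^\times$, from a theorem of Horinaga and Maeda, and it includes ball quotients.
We also prove that when the field, the form, the level and the signature with $p+q\geq3$ all vary, only finitely many connected Shimura varieties fail to be of general type.
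\end{abstract}
\maketitle

\section{Introduction}

A basic question about the quotient $X=\Gamma\bs\DD$ of a Hermitian symmetric domain by an arithmetic group is whether it is of general type.
For neat $\Gamma$, toroidal compactifications \cite{AMRT} and Mumford's proportionality theorem \cite{Mum} show that $X$ is of log general type, and $X$ becomes of general type at sufficiently deep level.

For an arbitrary $\Gamma$, a modular form gives a pluricanonical form on a smooth model only if it vanishes to high order at the cusps, along the branch divisors and along the noncanonical singularities.
Tai \cite{Tai} counted the conditions at the cusps for $\mathcal A_g$.
For orthogonal and unitary groups the usual strategy \cite{GHS,Ma,HMY,HM1} is to find one cusp form of low weight and to prove that the singularities are canonical.
In the unitary case both steps impose restrictions. The known cusp forms require a congruence condition on the rank or a split form, and over some fields noncanonical singularities occur in arbitrarily large dimension.

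The aim of this paper is to remove these restrictions.
We return to Tai's count and apply it to all the obstructions at once.
Each obstruction is controlled by a short vector in the lattice or in its dual, and the proportion of modular forms that it excludes is at most the probability that this vector is short at a random point of $X$.
Siegel's formula bounds the sum of these probabilities, uniformly in the lattice.
This gives explicit bounds for general type; see Theorem \ref{main}.

Our second result deals with the remaining signatures.
We show that $X$ is of general type whenever most of its points have large injectivity radius, and deduce that there are only finitely many exceptions altogether; see Theorems \ref{finite} and \ref{thin}.
This argument applies to the other irreducible domains as well.

\section{Main results}

\subsection{Shimura varieties}
Let $E$ be an imaginary quadratic field with discriminant $-D$, ring of integers $\OO_E$, class number $h_E$ and $w_E$ units.
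Let $V$ be an $E$-vector space with a Hermitian form $\langle\ ,\ \rangle$ of signature $(p,q)$, linear in the first variable. Throughout,
\[
1\le p\le q,\qquad N=p+q\geq3,\qquad n=pq,\qquad Q(x)=\langle x,x\rangle,\qquad \ee(a)=\exp(2\pi ia).
\]
We realize $\DD_{p,q}$ as the set of positive definite $p$-planes in $V_\C=V\otimes_E\C$.
(Using negative $q$-planes conjugates the complex structure and does not affect the Kodaira dimension.)
For an arithmetic subgroup $\Gamma\subset\U(V)(\Q)$ put $\Sh^0(\Gamma)=\Gamma\bs\DD_{p,q}$.
We call $\Gamma$ a \emph{congruence subgroup} if $\Gamma=\U(V)(\Q)\cap K$ for a compact open $K\subset\U(V)(\mathbb A_f)$.
The quotients by congruence subgroups are the connected components of unitary Shimura varieties.

\subsection{Kodaira dimension}
General type was known for every $\Gamma$ in the following cases.
\begin{itemize}
\item Horinaga and Maeda \cite[Theorem 2.3]{HM1}: $p\geq w_E$, $(p,q)\neq(2,2),(2,3)$, $N\equiv1\pmod{w_E}$ and $N\geq B(E)$, where $B(E)\in\{5,9,13,17,25\}$.
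\item Horinaga and Maeda \cite[Theorem 1.1]{HM2}: $V$ is split of signature $(p,p)$, and $p\geq13$ is odd or $p>c_E$ is even, where $c_E\in\{2,4,6,8\}$.
\item Horinaga, Maeda and Yamauchi \cite[Theorem 1.1]{HMY}: $p=1$, $q$ is even, $D>3$ is odd, and either $q>207$, or $q>12$ and $D>2557$.
\end{itemize}
All three use Arthur's multiplicity formula. Define $N_0=N_0(p,E)$ by
\begin{equation}\label{N0}
\begin{array}{c|ccccc}
 & D=3&D=4&D=7&D=8&D\geq11\\\hline
p=1&22&21&15&19&12\\
p=2&17&14&8&8&8\\
p\geq3&12&11&9&9&9
\end{array}
\end{equation}

\begin{thm}\label{main}
If $p+q\geq N_0(p,E)$, then $\Sh^0(\Gamma)$ is of general type for every arithmetic subgroup $\Gamma\subset\U(V)(\Q)$.
In particular, this holds for every $E$ and every signature with $p+q\geq22$.
\end{thm}

The theorem contains the three results above, apart from $N=7$ in \cite{HM1} and the split signature $(4,4)$ in \cite{HM2}. Those two cases occur only for $D\geq19$.

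\subsection{Finiteness}
Below the bound \eqref{N0} we prove the following.

\begin{thm}\label{finite}
Let $E$, $V$ and the congruence subgroup $\Gamma$ vary, subject only to $p+q\geq3$.
Up to isomorphism, only finitely many of the varieties $\Sh^0(\Gamma)$ are not of general type.
More precisely, the images of the corresponding groups $\Gamma$ in the groups $\PU(p,q)$ form finitely many conjugacy classes.
For $p\geq2$ the same holds for all arithmetic subgroups.
\end{thm}

This follows from Theorem \ref{main} and a general criterion.
Let $\DD$ be an irreducible bounded symmetric domain of dimension at least $2$, with its Bergman metric, and let $G=\mathrm{Aut}(\DD)^\circ$.
For a lattice $\Gamma\subset G$ and $X=\Gamma\bs\DD$, let $X_{\le R}$ be the image of the set of points moved by at most $2R$ by some nontrivial element of $\Gamma$.

\begin{thm}\label{thin}
There are $R,\eta>0$, depending only on $\DD$, with the following property. If $\Gamma\subset G$ is an arithmetic lattice and $\vol X_{\le R}\le\eta\vol X$, then $X$ is of general type.
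\end{thm}

\begin{cor}\label{higher}
If $\DD$ has rank at least $2$, then only finitely many conjugacy classes of lattices in $G$ have a quotient that is not of general type.
\end{cor}

Finiteness theorems of this kind were proved by Ma \cite{Ma} for the orthogonal groups of lattices of signature $(2,m)$ with $m\geq21$ or $m=17$, and in \cite{HMY} for ball quotients of even dimension $q>12$ with $D>3$ odd.

\begin{rem}
We do not claim that \eqref{N0} is optimal, and our proof of Theorem \ref{finite} does not list the exceptions.
The moduli space of cubic threefolds is unirational and birational to a quotient with $(p,q)=(1,10)$ and $D=3$ \cite{ACT}.
So the best bound valid for all $E$ and $p$ lies between $12$ and $22$.
\end{rem}

\section{The Reid--Shepherd-Barron--Tai sum}

\subsection{Cyclotomic estimates}
Let $\sigma\in\U(V)(\Q)$ have finite order and fix $z\in\DD_{p,q}$.
The eigenvalues of $\sigma$ on the tangent space $\Hom(z,z^\perp)$ are $\ee(a)$ for $n$ exponents $a\in[0,1)$. Their sum is the \emph{age} $\RT(\sigma)$.
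Let $f\in E[x]$ be irreducible of degree at least $2$, with roots of unity of order $o$ as its roots.
Let $X_f\subset[0,1)$ be the set of their exponents, and put
\[
c(f)=\inf_{\theta}\sum_{x\in X_f}\{x-\theta\},\qquad l(f)=\mathrm{lcm}(o,w_E).
\]
We use the following results of Horinaga and Maeda.

\begin{lem}[{\cite[Lemmas 4.2--4.5, Propositions 5.7 and 5.8]{HM1}}]\label{HM}\leavevmode
\begin{enumerate}
\item If $c(f)<1$, then one of the following holds: $\deg f=2$, $c(f)\geq\frac14$, $l(f)\le12$; or $\deg f=3$, $c(f)\geq\frac47$, $l(f)=14$; or $\deg f=4$, $c(f)\geq\frac{11}{15}$, $l(f)\le30$.
\item If $\sum_{x\in X_f}x<1$, then $X_f$ is $\frac18(1,3)$ with $D=8$, or $\frac18(1,5)$ or $\frac1{12}(1,5)$ with $D=4$, or $\frac1{12}(1,7)$ with $D=3$.
\item If $p\geq2$, $N\geq6$ and $\sigma$ has an eigenvalue on $V_\C$ outside $E$, then $\RT(\sigma)\geq1$.
\end{enumerate}
\end{lem}

\subsection{Elements of small age}
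Let $\gamma_j$ be Hermite's constant, and put $c_1=D^{-1/2}$ and $c_r=\gamma_{2r}/2$ for $r\geq2$.
The known values of $\gamma_4,\gamma_6,\gamma_8$ \cite{CS} and Blichfeldt's bound \cite{Bli} give
\begin{equation}\label{hermite}
c_2=2^{-1/2},\quad c_3=3^{-1/6},\quad c_4=1,\quad c_r\le\frac{((r+1)!)^{1/r}}\pi\le\frac{r+3}{2\pi}.
\end{equation}
In particular $c_r\le r/\sqrt8$ for $r\geq2$.
Put $\beta=\pi/2$ if $p=1$ and $\beta=1$ if $p\geq2$.
Let $\mathcal T$ be the set, possibly empty, of pairs $(R,\nu)$ listed for the given $p$ and $D$ in Table \ref{types}.

\begin{table}[htbp]
\caption{Elements of age less than $1$}\label{types}
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cccl}
\toprule
$p$&$D$&$(R,\nu)$&$(a_1,\dots,a_r)$\\\midrule
$1$&$\neq3,4,8$&$(2/\sqrt D,1)$&$\frac12(1)$\\
$1$&$8$&$(2^{-1/4},4)$&$\frac12(1),\ \frac18(1,3)$\\
$1$&$4$&$(2^{-1/2},6)$&$\frac14(1),\ \frac14(3),\ \frac1{12}(1,5)$\\
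&&$(1,3)$&$\frac14(2),\ \frac14(1,1),\ \frac18(1,5),\ \frac1{12}(1,3,5)$\\
&&$(2^{1/4},1)$&$\frac14(1,2),\ \frac14(1,1,1)$\\
$1$&$3$&$(2^{-1/2},6)$&$\frac16(1),\ \frac16(1,1),\ \frac1{12}(1,7)$\\
&&$(1,3)$&$\frac16(2),\ \frac16(1,2),\ \frac16(1,3),\ \frac16(1,1,1),$\\
&&&$\frac16(1,1,2),\ \frac16(1,1,1,1),\ \frac1{12}(1,2,7)$\\
&&$(\sqrt{3/2},1)$&$\frac16(3),\ \frac16(4),\ \frac16(5),\ \frac16(2,2),\ \frac16(1,4),\ \frac16(1,1,3),$\\
&&&$\frac16(1,2,2),\ \frac16(1,1,1,2),\ \frac16(1,1,1,1,1)$\\
&&$(3^{1/4},\frac12)$&$\frac16(2,3)$\\\midrule
$2,3$&$4$&$(2^{-1/2},4-p)$&$\frac14(1)$\\
$2$&$3$&$(2^{-1/2},4)$&$\frac16(1),\ \frac16(1,1)$\\
&&$(1,1)$&$\frac16(2)$\\
$3,4,5$&$3$&$(3^{-1/2},6-p)$&$\frac16(1)$\\
\bottomrule
\end{tabular}
\end{table}

\begin{lem}\label{small}
Assume that $N\geq N_0$ and $a=\RT(\sigma)<1$.
After multiplication by a unit, $\sigma$ is the identity on $z$, so that $W=(\sigma-1)V$ is negative definite.
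Let $0<a_1\le\dots\le a_r<1$ be the exponents of $\sigma$ on $W$, and put $d=|\det(1-\sigma|_W)|$, with $d=1$ if $W=0$. Then:
\begin{enumerate}
\item $d(1-a)\le\beta$;
\item if $W\neq0$, there is $(R,\nu)\in\mathcal T$ with $c_rd^{1/r}\le R$ and $1-a\le\nu a_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p\geq2$. All eigenvalues are units by Lemma \ref{HM} (3).
If two eigenvalues on $z$ were distinct, each of the $q$ eigenvalues on $z^\perp$ would contribute at least $1/w_E$ to the age. This is impossible, because $N\geq N_0$ implies $q\geq w_E$.

Let $p=1$, so that $N\geq12$, and let $\ee(\theta)$ be the eigenvalue on $z$.
Then $a$ is the sum of $\{x-\theta\}$ over all exponents $x$ of $\sigma$ on $V_\C$.
Suppose that the minimal polynomial $f$ of $\ee(\theta)$ over $E$ is nonlinear.
By Lemma \ref{HM} (1), each nonlinear factor $f'$ of the characteristic polynomial contributes at least $\deg(f')/8$. Each linear factor contributes at least $1/l(f)$.
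So $a$ is at least one of
\[
\tfrac14+\tfrac{N-2}{12},\qquad\tfrac47+\tfrac{N-3}{14},\qquad\tfrac{11}{15}+\tfrac{N-4}{30},
\]
and all of these are at least $1$. This contradiction proves the first assertion.

Now $a=p\sum a_j$ and $d=\prod2\sin\pi a_j$. For $r\geq1$ we have $d\le(2\pi a/pr)^r$, hence
$d(1-a)\le(2\pi/p)^r/(r+1)^{r+1}\le\beta$.
By Lemma \ref{HM} (2), the last column of Table \ref{types} lists all possible $(a_1,\dots,a_r)$ with $p\sum a_j<1$.
The inequalities in (2) follow for each entry from \eqref{hermite}.
\end{proof}

\section{Estimates for Hermitian lattices}

Every arithmetic group preserves an $\OO_E$-lattice, and general type passes to finite covers.
So until the end of Section \ref{kod} we take $\Gamma=\U(L)$ for a lattice $L\subset V$, and write $\DD=\DD_{p,q}$ and $X=\Gamma\bs\DD$.

\subsection{Short vectors}
Covolumes and duals of lattices in a complex space with a Hermitian form $H$ refer to the real bilinear form $2\operatorname{Re}H$.
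A \emph{normalized lattice} is a positive real multiple of a $\Gamma$-stable $\OO_E$-lattice in $V$ that has covolume $1$.
We rescale $L$ so that it is normalized. Its dual $L^\vee$ is then normalized too.
Let $\mathscr L$ be the family of the $2h_E$ normalized lattices
\[
\mathrm N(\mathfrak b)^{-1/2}\mathfrak bL,\qquad\mathrm N(\mathfrak b)^{-1/2}\mathfrak bL^\vee,
\]
where $\mathfrak b$ runs over representatives of the ideal classes, including $\OO_E$.

\begin{lem}\label{short}
Let $U\subset V$ be a subspace of dimension $r\geq1$, and let $H$ be a positive definite Hermitian form on $U_\C$.
Define $P\colon V_\C\to U_\C$ by $H(Px,y)=\langle x,y\rangle$ for $y\in U_\C$.
Suppose that $A\in\mathrm{GL}(U_\C)$ satisfies $APL\subset L$.
Then for each positive definite Hermitian form $T$ on $U_\C$ there are $\Lambda\in\mathscr L$ and $0\neq v\in\Lambda\cap U_\C$ with
\[
T(v)\le c_r\bigl(|\det A|\,{\det}_HT\bigr)^{1/r}.
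\]
If $r\geq2$, we may take $\Lambda=L$ or $L^\vee$.
\end{lem}

\begin{proof}
Put $M=L\cap U_\C$ and $M'=L^\vee\cap U_\C$.
Since $M'$ is primitive in $L^\vee$, the lattice $PL$ is the $H$-dual of $M'$.
As $APL\subset M$, the product of the $H$-covolumes of $M$ and $M'$ is at most $|\det A|^2$.
So one of them has $T$-covolume at most $|\det A|\det_HT$.
For $r\geq2$ the claim is now the definition of $\gamma_{2r}$.
For $r=1$, multiply this lattice by the $\mathrm N(\mathfrak b)^{-1/2}\mathfrak b$ that makes it free.
The covolume does not change, and $\OO_Ev$ has $T$-covolume $\sqrt D\,T(v)$.
\end{proof}

\subsection{Mean values}
For $v\in V_\C$ and $z\in\DD$, let $s_v(z)\geq0$ be the value of $Q$ on the orthogonal projection of $v$ to $z$.
Put $\kappa=(2\pi)^N/\bigl((p-1)!\,(q-1)!\bigr)$ and
\begin{align*}
C(x)&=\kappa\,\frac{\zeta(N-1)}{N-1}\Bigl(\frac{2\pi x}N\Bigr)^{N-1},\\
M(R,\nu)&=\kappa\Bigl(\zeta(N-1)+\frac{\pi R}{N-1}\Bigr)R^{N-1}\int_0^{\nu/N}s^{p-1}(1+s)^{q-1}\,ds.
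\end{align*}

\begin{prop}\label{mean}
Let $\Lambda$ be any normalized lattice. For $z$ distributed on $X$ according to the invariant probability measure,
\begin{enumerate}
\item the mean number of $0\neq v\in\Lambda$ with $Q(v)=0$ and $s_v(z)<2\pi x/N$ is at most $C(x)$;
\item the mean number of $v\in\Lambda$ with $-R\le Q(v)<0$ and $s_v(z)<\nu|Q(v)|/N$ is at most $M(R,\nu)$.
\end{enumerate}
\end{prop}

\begin{proof}
Rescale $\Lambda$ so that $\Lambda\subset V$ and $Q(\Lambda)\subset\Z$.
This multiplies the values of $Q$ and $s_v$ by some $\delta>0$, and the covolume becomes $\delta^N$.
For $b\in\Q$ with denominator $c=\den(b)$, and for $m\in\Z$, put
\[
\mathcal G(b)=c^{-2N}\sum_{v\in\Lambda/c\Lambda}\ee(bQ(v)),\qquad\mathfrak S(m)=\sum_{b\in\Q/\Z}\mathcal G(b)\ee(-bm).
\]
The singular series $\mathfrak S(m)$ is a product of local densities, so it is nonnegative.
For an integer $\mu\geq0$, Siegel's formula \cite{Weil} says that the mean number of nonzero $v\in\Lambda$ with $Q(v)=-\mu$ and $s_v(z)<t$ is
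\begin{equation}\label{siegel}
\kappa\,\delta^{-N}\mathfrak S(-\mu)\int_0^ts^{p-1}(s+\mu)^{q-1}\,ds.
\end{equation}
We use the formula for $\SU(V)$. As $N\geq3$, this group is transitive, locally and globally, on the nonzero vectors of given norm, and it and the stabilizers have Tamagawa number $1$.
By strong approximation the adelic mean is the mean over $X$.

Let $d_1,\dots,d_{2N}$ be the elementary divisors of $\Lambda\subset\Lambda^\vee$, so that $\prod d_i=\delta^{2N}$.
Expanding $|\mathcal G(b)|^2$ gives the usual bound
\begin{equation}\label{gauss}
|\mathcal G(b)|\le[\Lambda:\Lambda\cap b^{-1}\Lambda^\vee]^{-1/2}=\prod_{i=1}^{2N}\bigl(\den(bd_i)^{-N}\bigr)^{1/2N}.
\end{equation}
We have $\sum_{b\in\Q/\Z}\den(bd_i)^{-N}=d_i\sum_c\varphi(c)c^{-N}\le d_i\zeta(N-1)$.
H\"older's inequality therefore gives $\sum_{b\in\Q/\Z}|\mathcal G(b)|\le\delta\zeta(N-1)$.
With \eqref{siegel} for $\mu=0$ and $t=2\pi x\delta/N$, this proves (1).

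For (2), put $\ell=R\delta/(N-1)$ and $F(\mu)=\bigl(1+(R\delta-\mu)^2/\ell^2\bigr)^{-1}$.
For $0\le\mu\le R\delta$ we have $(\mu/R\delta)^{N-1}\le e^{-(R\delta-\mu)/\ell}\le F(\mu)$.
The Fourier transform satisfies $|\widehat F(b)|=\pi\ell e^{-2\pi\ell|b|}$, which decreases with $|b|$ and has integral $1$. Hence
\[
\sum_{b\in\Q^\times}\den(bd_i)^{-N}|\widehat F(b)|\le\sum_{c\geq1}c^{-N}\sum_{j\neq0}\Bigl|\widehat F\Bigl(\frac j{cd_i}\Bigr)\Bigr|\le d_i\zeta(N-1).
\]
Apply Poisson summation, separate the term $b=0$, and use \eqref{gauss} and H\"older's inequality for the other terms. We obtain
\[
\sum_{0<\mu\le R\delta}\mathfrak S(-\mu)\Bigl(\frac\mu{R\delta}\Bigr)^{N-1}\le\sum_{\mu\in\Z}\mathfrak S(-\mu)F(\mu)=\sum_{b\in\Q}\mathcal G(b)\widehat F(-b)\le\pi\ell+\delta\zeta(N-1).
\]
Summing \eqref{siegel} with $t=\nu\mu/N$ proves (2).
\end{proof}

\section{Extension of pluricanonical forms}

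\subsection{Modular forms and orders of vanishing}
Let $\widetilde\DD$ be the space of bases $u=(u_1,\dots,u_p)$ of the planes $z\in\DD$, and put $\rho(u)=\det(\langle u_i,u_j\rangle)$.
A modular form of weight $k$ is a $\Gamma$-invariant holomorphic function $f$ on $\widetilde\DD$ with $f(ug)=\det(g)^{-k}f(u)$ for $g\in\mathrm{GL}_p(\C)$.
Its Petersson norm $\|f\|=|f|\rho^{k/2}$ is a function on $X$, and it tends to $0$ at infinity if $f$ lies in the space $S_k$ of cusp forms.
Put $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\omega=-dd^c\log\rho$, a K\"ahler form on $\DD$.
By \cite{Mum}, as $k\to\infty$ through the multiples of a suitable integer,
\begin{equation}\label{dim}
\dim S_k=\frac{k^n}{n!}\int_X\omega^n+o(k^n).
\end{equation}
On the space of frames of the Grassmannian there is an $\mathrm{SL}(V_\C)$-invariant generator $\Omega(u)$ of the canonical bundle, homogeneous of degree $N$ in $\det g$.
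If $w_E\mid m$ and $f\in S_{Nm}$, then $f\Omega^m$ is a $\Gamma$-invariant $m$-canonical form.

Let $v$ be a nonzero vector of a normalized lattice with $Q(v)=-\mu\le0$. Let $\Gamma_v$ be its stabilizer, and put
\[
g_{v,\tau}=\exp\bigl(-i\tau\langle\,\cdot\,,v\rangle v\bigr)\qquad(\tau\in\C).
\]
These maps commute with $\Gamma_v$ and are unitary for real $\tau$. For $y\geq0$ they satisfy $g_{v,iy}\DD\subset\DD$ and
\begin{equation}\label{flow}
\rho(g_{v,iy}u)=\rho(u)\Bigl(1+\frac{1-e^{-2\mu y}}\mu\,s_v(z)\Bigr),
\end{equation}
where the fraction means $2y$ if $\mu=0$.
Indeed, $g_{v,iy}$ adds that fraction times $|\langle\,\cdot\,,v\rangle|^2$ to $Q$.

The function $\tau\mapsto f(g_{v,\tau}u)$ has a real period, since $g_{v,\tau}\in\Gamma$ for some real $\tau\neq0$.
So there is a Fourier expansion
\[
f=\sum_{\lambda\geq0}f_\lambda,\qquad f_\lambda(g_{v,\tau}u)=e^{i\lambda\tau}f_\lambda(u).
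\]
Let $\ord_vf$ be the least $\lambda$ with $f_\lambda\neq0$. It has the following meaning.

If $\mu>0$, then $g_{v,\tau}$ multiplies $v$ by $e^{i\mu\tau}$ and fixes $v^\perp$.
Hence $\mu^{-1}\ord_vf$ is the multiplicity of $f$ along $\{z\perp v\}$.

If $\mu=0$, let $I\subset V$ be a totally isotropic subspace with $v\in I_\C$.
The Fourier--Jacobi expansion at the cusp $I$ has the form $f=\sum_Tf_T$, where $T$ runs over Hermitian forms on $I_\C$ and
$f_T(g_{v',\tau}u)=e^{i\tau T(v')}f_T(u)$ for all $v'\in I_\C$.
For a cusp form only positive definite $T$ occur. Thus $\ord_vf=\min\{T(v):f_T\neq0\}$.

\subsection{Interior and boundary points}
The next criterion needs no canonical model, and it treats branch divisors, singularities and cusps of every rank together.

\begin{prop}\label{extend}
Assume that $N\geq N_0$ and $w_E\mid m$. Suppose that $f\in S_{Nm}$ satisfies
\begin{enumerate}
\item[(a)] $\ord_vf\geq2\pi\beta m/\sqrt D$ for all isotropic $0\neq v\in\Lambda\in\mathscr L$;
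\item[(b)] $\ord_vf\geq2\pi m/\sqrt8$ for all isotropic $0\neq v\in L\cup L^\vee$;
\item[(c)] $\ord_vf\geq\nu m|Q(v)|$ for all $(R,\nu)\in\mathcal T$ and $v\in\Lambda\in\mathscr L$ with $-R\le Q(v)<0$.
\end{enumerate}
Then $f\Omega^m$ is a regular $m$-canonical form on a smooth projective model of $X$.
\end{prop}

\begin{proof}
Let $X^\circ\subset X$ be the open set over which $\DD\to X$ is unramified. Let $\widetilde X\supset X^\circ$ be a smooth projective compactification whose boundary is a divisor.
It suffices to prove regularity at a general point of a boundary component.
Take coordinates $(x,x')$ there, with the component given by $x=0$, and put $x=\ee(\tau)$.
The inclusion of $\{x\neq0\}$ lifts to a holomorphic map $\Phi(\tau,x')$ into $\DD$, with $\Phi(\tau+1,x')=\gamma\Phi(\tau,x')$ for some $\gamma\in\Gamma$. We may multiply $\gamma$ by a unit.

\emph{Step 1: reduction to a growth estimate.}
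The map $\Phi$ is the period map of a polarized variation of Hodge structure of weight one. By the theorems of Borel and Schmid \cite[(4.5), (4.12), (6.16)]{Sch}, the following hold.
The Jordan decomposition is $\gamma=\sigma e^\NN$, where $\sigma$ has finite order $e$ and $\NN^2=0$.
The image $I$ of $\NN$ is totally isotropic, and
\[
\NN=-i\sum_{j=1}^{s}\langle\,\cdot\,,v_j\rangle v_j
\]
for a basis $v_1,\dots,v_s$ of $I_\C$.
Finally, for large $y_0$ and $\tau'=\tau-iy_0$, the map $\Psi=e^{-\tau'\NN}\Phi$ is holomorphic in $(x^{1/e},x')$ near the origin and takes values in $\DD$.

We have $\Psi(\tau+1,x')=\sigma\Psi(\tau,x')$, so $\sigma$ fixes $z=\Psi(0,0)$. Put $a=\RT(\sigma)$.
Write nearby planes as graphs of $Z\in\Hom(z,z^\perp)$, with the corresponding bases $u(Z)$. Choose linear coordinates $Z_1,\dots,Z_n$ in which $\sigma$ is diagonal, with exponents $b_1,\dots,b_n\in[0,1)$.
The invariance of $\Omega$ under $e^{\tau'\NN}$ gives, up to a constant,
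\[
\Phi^*(f\Omega^m)=f\bigl(e^{\tau'\NN}u(\Psi)\bigr)J^m\Bigl(\frac{dx}x\wedge dx'\Bigr)^m,\qquad J=\det\bigl(\partial_\tau\Psi+\NN(\Psi),\ \partial_{x'}\Psi\bigr),
\]
where $\NN$ is viewed as a vector field. This vector field is $\sigma$-invariant.
So $Z_j(\Psi)$ and the entries of the $j$-th row of the matrix are holomorphic in $(x^{1/e},x')$ and are multiplied by $\ee(b_j)$ under $\tau\mapsto\tau+1$.
They are therefore $O(|x|^{b_j})$, and $J=O(|x|^a)$. Hence it suffices to prove
\begin{equation}\label{goal}
f\bigl(e^{\tau'\NN}u(\Psi)\bigr)=O\bigl(|x|^{m(1-a)}\bigr).
\end{equation}
The left side is bounded, by the Fourier--Jacobi expansion when $\NN\neq0$. So we may assume that $a<1$.
We normalize $\sigma$ as in Lemma \ref{small} and use the notation $W,r,a_1,d$ of that lemma.

\emph{Step 2: the case $\NN=0$.}
If $W=0$, then $\Phi$ is holomorphic in $(x,x')$ and the form is regular.
Otherwise $\sigma=\gamma$ preserves $L$. Apply Lemma \ref{short} with $U=W$, $H=T=-Q|_W$ and $A=1-\sigma$, noting that $AP=\sigma-1$.
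Together with Lemma \ref{small} (2), it gives $(R,\nu)\in\mathcal T$ and $v\in\Lambda\cap W_\C$ with $\Lambda\in\mathscr L$, $-R\le Q(v)<0$ and $1-a\le\nu a_1$.
By (c), $f$ has multiplicity at least $\nu m$ along the submanifold defined by $\langle u_i,v\rangle=0$ for all $i$.
These functions are linear combinations of coordinates $Z_j$ with $b_j\geq a_1$.
So $f(u(\Psi))=O(|x|^{\nu ma_1})$, which gives \eqref{goal}.

\emph{Step 3: the case $\NN\neq0$.}
The skew-adjoint nilpotent map $\NN$ commutes with $\sigma$, so it preserves the definite space $W$ and vanishes on it.
Let $\chi\in\OO_E[t]$ be the characteristic polynomial of $\sigma|_W$.
Checking on $W$ and on $W^\perp$, we find
\[
\chi(\gamma)(\gamma-1)=\chi(1)\NN.
\]
Hence $\chi(1)\NN L\subset L$, and $|\chi(1)|=d$.
Let $H$ be the form on $I_\C$ for which the $v_j$ are orthonormal. The map $P$ of Lemma \ref{short} is then $i\NN$, and that lemma applies with $A=-i\chi(1)$.
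So for each $T$ with $f_T\neq0$ there is a vector $v$ as in the lemma with
\[
\ord_vf\le T(v)\le c_s\,d\,({\det}_HT)^{1/s}\le\frac{c_s}s\,d\,\tr_HT.
\]
If $s=1$, use (a) and $c_1=D^{-1/2}$. If $s\geq2$, then $p\geq2$ and $\beta=1$, and we use (b) and $c_s/s\le1/\sqrt8$.
In both cases Lemma \ref{small} (1) gives
\[
\tr_HT\geq2\pi\beta m/d\geq2\pi m(1-a).
\]
Since $f(e^{\tau'\NN}u)=\sum_Te^{i\tau'\tr_HT}f_T(u)$ and $u(\Psi)$ stays in a compact subset of $\widetilde\DD$, we obtain \eqref{goal}.
\end{proof}

\section{Obstruction spaces}

We now count the conditions imposed by one vector.
The first lemma uses Okounkov bodies \cite{LM}. The degeneration to monomials in its proof is an idea of Witt Nystr\"om \cite{WN}.

\begin{lem}\label{okounkov}
Let $Y$ be a connected complex orbifold of dimension $n$, and let $\mathcal M$ be a line bundle with a continuous metric of curvature $\theta\geq0$.
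Let $\mathcal R=\bigoplus_{k\geq1}\mathcal R_k$, with $\mathcal R_k\subset H^0(Y,\mathcal M^k)$, be a graded algebra of sections whose norms tend to $0$ at infinity.
Suppose that the ratios of some $n+1$ elements of one $\mathcal R_k$ are local coordinates at a point with trivial stabilizer.
Then $\limsup_k n!\dim\mathcal R_k/k^n\le\int_Y\theta^n$.
\end{lem}

\begin{proof}
We may assume that the integral is finite. Center the coordinates $z_1,\dots,z_n$ at the point.
For $F\neq0$ let $\alpha(F)\in\Z_{\geq0}^n$ be the lexicographically smallest exponent in its Taylor series.
Let $\Delta$ be the convex hull of all $\alpha(F)/k$ with $0\neq F\in\mathcal R_k$.
It has nonempty interior, and $\dim\mathcal R_k\le\#(k\Delta\cap\Z^n)$.
So it suffices to prove that $n!\vol\Delta\le\int\theta^n$, which also shows that $\Delta$ is bounded.
Passing to powers, we need only bound the volume of the convex hull of the $\alpha(F_j)/k$ for finitely many $F_j$ in one $\mathcal R_k$.

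Let $\phi$ be the weight of the metric. For constants $\epsilon_j>0$ put $\psi=\frac1k\log\sum\epsilon_j|F_j|^2$.
Each set $\{\psi+C>\phi\}$ is relatively compact in the complement $Y'$ of the common zeros of the $F_j$.
The comparison principle of Bedford and Taylor, followed by $C\to\infty$, gives $\int_{Y'}(dd^c\psi)^n\le\int_Y\theta^n$.

Choose positive weights $b_1,\dots,b_n$ such that $z^{\alpha(F_j)}$ is the unique monomial of least weight in $F_j$, for each $j$.
Substitute $\epsilon^{b_i}z_i$ for $z_i$, and choose $\epsilon_j$ to normalize the coefficient of this monomial.
As $\epsilon\to0$, the function $k\psi$ converges smoothly on compact subsets of $(\C^\times)^n$ to $\log\sum|z^{\alpha(F_j)}|^2$.
The Monge--Amp\`ere mass of this limit is $n!$ times the volume of the convex hull of the $\alpha(F_j)$. The lemma follows.
\end{proof}

For $v$ as in the previous section and $t>0$, put $B(v,t)=\{z\in\DD:s_v(z)<t\}$.
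This is a tube around $\{z\perp v\}$ if $Q(v)<0$, and a horoball if $Q(v)=0$.
Metrics modified along horoballs were used for torsion-free ball quotients by Bakker and Tsimerman \cite{BT}. Here we do not need $\Gamma_v\bs B(v,t)$ to embed in $X$.

\begin{prop}\label{count}
The codimension of $\{f\in S_k:\ord_vf\geq tk\}$ in $S_k$ is at most
\[
\frac{k^n}{n!}\int_{\Gamma_v\bs B(v,t)}\omega^n+o(k^n).
\]
\end{prop}

\begin{proof}
Write $B=B(v,t)$ and $g_\tau=g_{v,\tau}$.
Let $\DD_v=\bigcup_{y\geq0}g_{-iy}\DD$, an increasing union of open sets in the Grassmannian, and put $Y=\Gamma_v\bs\DD_v$.
The Fourier components $f_\lambda$ extend to $\DD_v$ by their transformation law.
Let $\mathcal R_k$ be spanned by the products of Fourier components of cusp forms with total weight $k$ and total frequency $\lambda<tk$.
The subspace in question is the kernel of $f\mapsto\sum_{\lambda<tk}f_\lambda\in\mathcal R_k$.
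So it suffices to apply Lemma \ref{okounkov} to $\mathcal R$, and we may assume that $\mathcal R\neq0$.

\emph{The metric.}
For a basis $u$ of $z\in\DD_v$ put
\[
\phi(u)=\min\bigl\{2ty-\log\rho(g_{iy}u):y\geq0,\ g_{iy}z\in\DD\bigr\}.
\]
By \eqref{flow}, the expression in braces is convex in $y$, with derivative $2(t-s_v(g_{iy}z))$, and $s_v(g_{iy}z)$ decreases to $0$.
So the minimum is attained at the first time $y(z)$ at which $g_{iy}z$ lies in the closure $\overline B$ of $B$ in $\DD$.
The function $\phi$ is plurisubharmonic by Kiselman's minimum principle \cite{Kis}. It is of class $C^{1,1}$, because $y(z)$ is locally Lipschitz.
On $B$ it equals $-\log\rho$.
Off $\overline B$ it satisfies $\phi(g_\tau u)=\phi(u)-2t\operatorname{Im}\tau$ for small $\tau$, so $dd^c\phi$ vanishes along the orbits and $(dd^c\phi)^n=0$.
Therefore $\int_Y(dd^c\phi)^n=\int_{\Gamma_v\bs B}\omega^n$.

\emph{Decay at infinity.}
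The map $\Gamma_v\bs\overline B\to X$ is proper.
Indeed, let $z\in\overline B$ and $\gamma\in\Gamma$ with $\gamma z$ in a fixed compact set.
The positive definite majorant of $Q$ at $\gamma z$ takes the value $2s_v(z)+\mu\le2t+\mu$ on $\gamma v$. So only finitely many vectors $\gamma v$ occur.

For a cusp form $f$, the function $\|f_\lambda\|(z)$ is at most the maximum of $\|f\|(g_\tau z)$ over a real period of $\tau$.
Hence it is bounded and tends to $0$ at infinity on $\Gamma_v\bs\overline B$.
If $F$ is a product of such components, of weight $k$ and frequency $\lambda<tk$, then
\[
|F(u)|^2e^{-k\phi(u)}=e^{-2(tk-\lambda)y(z)}\,\|F\|^2(g_{iy(z)}z).
\]
This tends to $0$ at infinity on $Y$.

\emph{Local coordinates.}
There are $n+1$ cusp forms of equal weight whose ratios have nonzero Jacobian.
By multilinearity, the same is true of suitable Fourier components of these forms.
Multiply them by a high power of a nonzero product $F$ as above. This moves them into $\mathcal R$ without changing their ratios.
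\end{proof}

\section{The Kodaira dimension}\label{kod}

\begin{thm}\label{criterion}
Assume that $N\geq N_0$, and put
\[
\Theta=\frac2{w_E}\Bigl(h_E\,C\bigl(\beta/\sqrt D\bigr)+C\bigl(1/\sqrt8\bigr)+h_E\sum_{(R,\nu)\in\mathcal T}M(R,\nu)\Bigr).
\]
Then $\dim H^0(\widetilde X,mK_{\widetilde X})\geq(1-\Theta-o(1))\dim S_{Nm}$ as $m\to\infty$ through the multiples of a suitable integer.
\end{thm}

\begin{proof}
Put $k=Nm$. Each condition in Proposition \ref{extend} has the form $\ord_vf\geq t_vk$ and depends only on the $\Gamma$-orbit of $v$.
The vectors in (c) form finitely many orbits.
In (a) and (b) it suffices to use a shortest vector of each lattice on each isotropic line, since $\ord_{cv}=|c|^2\ord_v$. These also form finitely many orbits.

The kernel of the action of $\Gamma$ on $\DD$ is $\OO_E^\times$, and it meets $\Gamma_v$ trivially. Unfolding gives
\[
\int_{\Gamma_v\bs B(v,t)}\omega^n=\frac1{w_E}\int_X\#\{v'\in\Gamma v:s_{v'}(z)<t\}\,\omega^n.
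\]
By Proposition \ref{mean}, the sum of the left sides over all the conditions is at most $\Theta\int_X\omega^n$.
Now apply Propositions \ref{count} and \ref{extend} together with \eqref{dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Appendix \ref{num} shows that $\Theta<1$ for $N\geq N_0$.
By Theorem \ref{criterion} and \eqref{dim}, the plurigenera of $\widetilde X$ grow like $m^n$.
\end{proof}

\section{Finiteness and other groups}

\subsection{The thin part}
The convergence of Bergman kernels along towers of coverings goes back to Kazhdan \cite{Kaz}. We use a local version of it, together with the following inequality.

\begin{thm}[Diskant inequality, {\cite[Theorem F]{BFJ}}]\label{diskant}
Let $\alpha,\xi$ be nef and big classes on a smooth projective variety of dimension $n\geq2$. Let $s$ be the largest number such that $\alpha-s\xi$ is pseudoeffective. Then
\[
(\alpha^{n-1}\xi)^{\frac n{n-1}}-(\alpha^n)(\xi^n)^{\frac1{n-1}}\geq\Bigl((\alpha^{n-1}\xi)^{\frac1{n-1}}-s(\xi^n)^{\frac1{n-1}}\Bigr)^n.
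\]
\end{thm}

If $\xi-\alpha$ is effective, then $\alpha^n\le\alpha^{n-1}\xi\le\xi^n$.
Hence there is $\epsilon_n>0$, depending only on $n$, such that
\begin{equation}\label{slope}
\xi-\alpha\text{ effective and }\alpha^n\geq(1-\epsilon_n)\xi^n\quad\Longrightarrow\quad s>9/10.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thin}]
Let $n=\dim\DD$, and let $\omega$ now be the Chern form of the invariant metric on $K_\DD$.

\emph{Step 1: Bergman kernels.}
For $k=2,3$ let $b_k$ be the reproducing kernel of the square integrable holomorphic $k$-canonical forms on $\DD$. On the diagonal, $dd^c\log b_k=k\omega$.
Since $k\geq2$, the norm of $b_k(\,\cdot\,,z)$ is integrable for the invariant measure.
The series $b_k^\Gamma=\sum_{\gamma\in\Gamma}\gamma^*b_k$, with $\gamma$ acting on the first variable, is the reproducing kernel of the space $H_k$ of $k$-canonical cusp forms for $\Gamma$ \cite{Car}.

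Let $z\in\DD$ lie over a point outside $X_{\le R}$, with $R>2$, and let $z',z''$ be within distance $1$ of $z$.
The unit balls about the points $\gamma z'$ are disjoint. By the mean value inequality,
\[
\sum_{\gamma\neq1}\|b_k(\gamma z',z'')\|\le C\int_{\mathrm{dist}(x,z'')>2R-3}\|b_k(x,z'')\|\,\omega^n(x).
\]
The right side depends only on $\DD$ and $R$, and it tends to $0$ as $R\to\infty$.
By the Cauchy estimates, for any $\epsilon>0$ we can choose $R$ so that
\begin{equation}\label{berg}
dd^c\log\bigl(b_2^\Gamma b_3^\Gamma\bigr)\geq5(1-\epsilon)\omega\qquad\text{on }X\setminus X_{\le R}.
\end{equation}

\emph{Step 2: forced vanishing.}
Let $\mathcal L$ be the ample $\Q$-line bundle on the Baily--Borel compactification $X^*$ that is induced by $K_\DD$.
Choose a resolution $\pi\colon\widetilde X\to X^*$ on which the products $f_2f_3$, with $f_k\in H_k$, define a morphism to projective space. Let $A$ be the pullback of a hyperplane.
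Put $\xi=\pi^*\mathcal L$, and write
\[
\xi=K_{\widetilde X}+\sum_i(1-a_i)E_i,\qquad Z=\sum_{a_i<1}(1-a_i)E_i.
\]
By \cite{AMRT,Mum} and the ramification formula for a neat cover, $\xi^n=\int_X\omega^n$, all $a_i$ are nonnegative, and $a_i=0$ only for divisors over the boundary.

A nonzero $f\in H_k$ is a rational $k$-canonical form on $\widetilde X$, so as such it has integral order along $E_i$.
Its order as a section of $k\xi$ is therefore $j-ka_i$ with $j\in\Z$.
This order is nonnegative, and it is positive over the boundary. Hence $j\geq\max(1,\lceil ka_i\rceil)$.
For $0\le a<1$ we have
\[
\max(1,\lceil2a\rceil)+\max(1,\lceil3a\rceil)-5a\geq\frac{1-a}2,
\]
as one checks on the four intervals cut out by $\frac13,\frac12,\frac23$.
So all the products $f_2f_3$ vanish along $Z/2$. With $\alpha=A/5$, the class $\xi-Z/10-\alpha$ is effective.

\emph{Step 3: bigness.}
For the basis of products of orthonormal bases, the form in \eqref{berg} is the pullback of the Fubini--Study form.
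Thus $\alpha^n\geq(1-\epsilon)^n(1-\eta)\xi^n$.
Choose $\epsilon$ and $\eta$ with $(1-\epsilon)^n(1-\eta)\geq1-\epsilon_n$.
By \eqref{slope}, $\alpha-s\xi$ is pseudoeffective for some $s>9/10$, and then so is $10(1-s)\xi-Z$.
Since $10(1-s)<1$ and $\xi$ is big, $\xi-Z$ is big.
As $K_{\widetilde X}-(\xi-Z)$ is effective, $K_{\widetilde X}$ is big.
\end{proof}

\subsection{Benjamini--Schramm convergence}
A sequence of quotients $X_i$ \emph{BS-converges} to $\DD$ if $\vol(X_i)_{\le R}/\vol X_i\to0$ for every $R$.
By Theorem \ref{thin}, almost all members of such a sequence of arithmetic quotients are of general type.
(For another recent use of limits of lattices, to bound branch divisors of orthogonal modular varieties, see \cite{LW}.)

\begin{proof}[Proof of Corollary \ref{higher}]
The group $G$ is simple and center-free, of real rank at least $2$, so it has property (T) and its lattices are arithmetic.
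By \cite[Theorem 1.5]{ABB}, the quotients by any sequence of pairwise nonconjugate lattices in $G$ BS-converge to $\DD$. Apply Theorem \ref{thin}.
\end{proof}

In rank one we need the congruence condition.
BS-convergence of arithmetic quotients is studied in much greater generality by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. We claim no novelty for the special case below, and include a proof for completeness.

\begin{lem}\label{BS}
Fix $(p,q)$. Let $\Gamma_i\subset\U(V_i)(\Q)$ be congruence subgroups, over imaginary quadratic fields that may vary. Suppose that their images $\overline\Gamma_i$ in $G=\PU(p,q)$ are pairwise nonconjugate.
Then the $\Sh^0(\Gamma_i)$ BS-converge to $\DD_{p,q}$.
\end{lem}

\begin{proof}
Suppose not. A subsequence of the associated invariant random subgroups then has a nontrivial limit \cite[Section 3]{ABB}.
By the Borel density theorem for invariant random subgroups \cite[Section 2]{ABB}, the support of the limit contains a Zariski dense subgroup.
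After conjugating and passing to a subsequence, we obtain finite tuples $\mathbf h_i$ in $\overline\Gamma_i$ converging to a tuple $\mathbf h$ that generates a Zariski dense subgroup $H$ of $G\subset\mathrm{GL}(\mathfrak g)$.

The trace on $\mathfrak g$ of a given word in $\mathbf h_i$ is an integer, so it is eventually constant.
Finitely many words determine the character, and $H$ acts absolutely irreducibly.
Hence $\mathbf h_i=c_i\mathbf hc_i^{-1}$ for large $i$, with $c_i\to1$ in $\mathrm{GL}(\mathfrak g)$.
These $c_i$ normalize the Zariski closure of $G$, so eventually they lie in $\R^\times G$.
We may thus assume that $H\subset\overline\Gamma_i$ for all $i$.

By Burnside's theorem, the $\Q$-span of $H$ is the rational structure that $V_i$ induces on $\mathrm{End}(\mathfrak g)$.
So all the groups $\SU(V_i)$ are identified with one $\Q$-group $\widetilde G$.
Commutators of elements of $H$ lift canonically to $\widetilde G(\Q)$. They generate a Zariski dense subgroup that lies in every congruence subgroup $\Gamma_i\cap\widetilde G(\Q)$.
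By strong approximation for Zariski dense subgroups \cite{MVW}, its closure in $\widetilde G(\mathbb A_f)$ is open.
Hence all the $\overline\Gamma_i$ contain one fixed lattice.
This is impossible, since a lattice in $G$ is contained in only finitely many lattices \cite{Wang}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Theorem \ref{main}, only the finitely many signatures with $N\le21$ remain.
For $p\geq2$ apply Corollary \ref{higher}. For $p=1$ apply Lemma \ref{BS} and Theorem \ref{thin}.
\end{proof}

\appendix
\section{Numerical checks}\label{num}

We verify that $\Theta<1$ for $N\geq N_0$.

\emph{Reduction to $N=N_0$.}
Replacing $q$ by $q+1$ multiplies $C(x)$ by at most $4\pi^2x/(Nq)$, and $M(R,\nu)$ by at most $2\pi R(1+\nu/N)/q$.
For $N\geq N_0$ and all the terms of $\Theta$, we have $4\pi^2x/N<2$ and $2\pi R(1+\nu/N)<q$.
So $\Theta$ decreases with $q$.
If $p>N_0/2$, then $\mathcal T$ is empty, and the symmetry of $C$ in $p$ and $q$ lets us decrease $p$ as well.

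\emph{Reduction to finitely many fields.}
We have $h_E=1$ for $D\le11$, and counting reduced binary forms gives $h_E\le D/3$ in general.
Hence $h_ED^{-7/2}\le7^{-7/2}$ for $D\geq7$, and $h_ED^{-11/2}\le11^{-11/2}$ for $D\geq11$.
So the case $D\geq7$, $p\geq2$ reduces to $D=7$, and the case $D\geq11$, $p=1$ reduces to $D=11$.

\emph{The remaining values.}
The integrals in $M(R,\nu)$ are integrals of polynomials. Evaluating at $N=N_0$ gives the following upper bounds for $\Theta$, where the last row is the maximum over $3\le p\le N_0/2$.
\[
\begin{array}{c|ccccc}
 & D=3&D=4&D=7&D=8&D\geq11\\\hline
p=1&0.90&0.89&0.37&0.36&0.61\\
p=2&0.68&0.71&0.97&0.97&0.97\\
p\geq3&0.94&0.48&0.50&0.50&0.50
\end{array}
\]
The three closest cases are as follows.
\begin{itemize}
\item For $D=7$ and $(p,q)=(2,6)$, we have $\Theta<1.0084\cdot533.1\cdot(7^{-7/2}+8^{-7/2})<0.964$.
\item For $D=3$ and $(p,q)=(3,9)$, the term $M(3^{-1/2},3)$ contributes less than $\frac13\cdot1.1654\cdot111.55\cdot0.0215<0.932$. The terms $C$ contribute less than $0.003$.
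\item For $D=3$ and $(p,q)=(1,21)$, the four pairs in Table \ref{types} contribute less than $0.001$, $0.038$, $0.306$ and $0.547$. The terms $C$ contribute less than $10^{-6}$.
\end{itemize}

\end{document}
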